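\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\ray}{ray}

\title{Indistinguishability of the components of the\\ wired minimal spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the components of the Wired Minimal Spanning Forest (WMSF) of a unimodular quasitransitive graph are indistinguishable whenever critical percolation satisfies the triangle condition. It follows that, on these graphs, the assumption FMSF$\neq$WMSF can be removed from the known theorem on the free forest (FMSF). This confirms a conjecture of Lyons, Peres and Schramm for $\Z^d$ with $d\geq 11$ and, using the recently announced triangle condition for nonamenable graphs, for every nonamenable unimodular quasitransitive graph. We also show that the conjecture does not extend to unimodular random graphs: there is one of bounded degree whose minimal spanning forest consists of exactly two trees, and these are not isomorphic.
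\end{abstract}

\section{Introduction}

We prove that the components (\emph{trees}) of the Wired Minimal Spanning Forest cannot be told apart by invariant properties, provided that the underlying graph satisfies the triangle condition (Definition \ref{d.tri}). Earlier theorems of this kind for minimal spanning forests concern trees with infinitely many ends. The trees considered here have one end. Background on these forests can be found in \cite{LP,LPS}.

Our results are the following.

\begin{theorem}\label{main}
Let $G$ be a unimodular quasitransitive graph that satisfies the triangle condition.
\begin{enumerate}
\item The components of the WMSF are indistinguishable, even by invariant properties that depend on the edge labels.
\item The components of the FMSF are indistinguishable by automorphism-invariant properties, whether or not the FMSF differs from the WMSF.
\end{enumerate}
\end{theorem}

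\begin{corollary}\label{cor}
Both conclusions of Theorem \ref{main} hold for
\begin{enumerate}
\item $\Z^d$ with $d\geq 11$, and sufficiently spread-out lattices of dimension $d\geq 7$;
\item every nonamenable unimodular quasitransitive graph, and in particular every Cayley graph of a nonamenable group.
\end{enumerate}
\end{corollary}

The triangle condition for the first class is due to Hara and Slade \cite{HS} and Fitzner and van der Hofstad \cite{FH}. For the second class it follows from the inequality $p_c<p_{2\to2}$, which says that the two-point function is a bounded operator on $\ell^2(V)$ for some $p>p_c$. This inequality is proved for all nonamenable quasitransitive graphs in a recent preprint of OpenAI \cite{O}, and Part 2 of the corollary is the only result below that relies on that preprint. Published proofs cover, among others, nonamenable hyperbolic graphs \cite{H1} and products of a regular tree of degree at least 3 with a quasitransitive graph \cite{H2}. The WMSF has infinitely many trees on all graphs in the corollary. For the lattices this is a recent theorem of Bai, Gu and Peres \cite{BGP}; for nonamenable graphs see \cite{LPS}.

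\begin{theorem}\label{counter}
There is an ergodic unimodular random graph of bounded degree, with $p_c=1/2$ and no infinite cluster at $p_c$, on which almost surely the FMSF and the WMSF coincide and consist of exactly two trees. The two trees are not isomorphic.
\end{theorem}

Lyons, Peres and Schramm conjectured that the components of both minimal spanning forests are indistinguishable on every unimodular transitive graph (Conjecture 6.11 in \cite{LPS}). For the FMSF, under the assumption FMSF$\neq$WMSF, this was proved by Chifan and Ioana \cite{CI} with operator algebras and by Tim\'ar \cite{T} with a probabilistic argument. That assumption is equivalent to $p_c<p_u$, so it fails on every amenable graph. We know of no earlier theorem that covers a disconnected WMSF. For one-ended forests, indistinguishability was proved by Hutchcroft and Nachmias \cite{HN} for the wired uniform spanning forest, and by Baccelli and Khezeli \cite{BK} for forests of coalescing Markov trajectories and related models. In these models the path from a vertex to infinity comes from a Markov chain such as a random walk. Here it comes from invasion percolation, whose law keeps changing as it approaches criticality.

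The results of \cite{T}, including the statement that there are one or infinitely many trees, and those of \cite{HN} hold on unimodular random graphs in the sense of \cite{AL}. Theorem \ref{counter} shows that in that generality the assumption FMSF$\neq$WMSF cannot simply be dropped, either for indistinguishability or for the number of trees. We do not prove the whole conjecture. It remains open on amenable transitive graphs where the triangle condition is false or unknown, such as $\Z^d$ for $3\leq d\leq 10$.

Part 2 of Theorem \ref{main} follows from Part 1 if the two forests coincide, and is Theorem 1.2 of \cite{T} otherwise. Part 1 is deduced in Section \ref{s.ind} from Propositions \ref{reroute} and \ref{thin} and Lemma \ref{late}. Theorem \ref{counter} is proved at the end of that section. Capacity is also used to study the invasion in \cite{BGP}, on $\Z^d$ and under a pointwise estimate on the two-point function. We use no results from that paper in the proofs.

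\medskip
Let $G=(V,E)$ be infinite, connected and locally finite, with maximal degree $\Delta$. Fix a closed unimodular group $\Gamma$ of automorphisms with finitely many orbits, and a vertex $o$. An edge \emph{meets} a set $K\subset V$ if it has an endpoint in $K$, and $\partial K$ is the set of edges $(x,y)$ with $x\in K$, $y\notin K$. Let $\lambda(e)$, $e\in E$, be independent uniform labels in $[0,1]$. An edge is \emph{$p$-open} if its label is at most $p$. Let $I_p$ be the set of vertices in infinite $p$-open clusters, and $\theta(p)=\max_x\P(x\in I_p)$. Let $C_x$ be the \emph{critical cluster} of $x$, that is, its $p_c$-open cluster, and let $\tau(x,y)=\P(y\in C_x)$. We write $a\lesssim b$ if $a\leq Cb$ with a constant $C$ that depends only on $G$ and $\Gamma$.

\begin{definition}({\bf Minimal Spanning Forests})
The FMSF consists of the edges whose label is not the largest on any cycle. The WMSF, denoted by $F=F(\lambda)$, consists of the edges whose label is not the largest on any cycle or biinfinite simple path.
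\end{definition}

\begin{definition}({\bf Types})
A \emph{type} is a measurable $\Gamma$-invariant function $f(\lambda,x)\in\{0,1\}$ that is constant on each tree of $F(\lambda)$. We call $x$ \emph{red} if $f(\lambda,x)=1$ and \emph{blue} otherwise. The trees are \emph{indistinguishable} if for every type, either all vertices are red a.s.\ or all vertices are blue a.s.
\end{definition}

\begin{definition}({\bf Triangle condition})\label{d.tri}
$G$ satisfies the triangle condition if
$$\nabla:=\max_x\sum_{v,w}\tau(x,v)\tau(v,w)\tau(w,x)<\infty .$$
\end{definition}

We assume this condition until the proof of Theorem \ref{counter}. It implies $p_c<1$ and the following estimates, uniformly in $x$, $0<\eps\leq \min\{p_c,1-p_c\}$ and $m>0$:
\begin{equation}\label{mf}
\E|\text{$(p_c-\eps)$-open cluster of }x|\lesssim\eps^{-1},\qquad
\eps\lesssim\theta(p_c+\eps)\lesssim\eps,\qquad
\P(|C_x|\geq m)\lesssim m^{-1/2}.
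\end{equation}
These go back to \cite{AB,AN,BA}; for quasitransitive graphs see Section 7 of \cite{H2} and the introduction of \cite{H3}. In particular, critical clusters are finite. We will use two consequences, for $m>0$ and $\ell\geq1$:
\begin{equation}\label{mf2}
\E\big[|C_x|\wedge m\big]\lesssim\sqrt m,\qquad
\sum_y\P(\text{a $p_c$-open path of length at most $\ell$ joins $x$ to $y$})\lesssim\ell .
\end{equation}
The second one is known from \cite{KN}. It follows from \eqref{mf}, since such a path survives with probability at least $1/2$ when edges are deleted independently with probability $1/(2\ell)$.

\begin{definition}({\bf Invasion})
Let $K_0=\emptyset$, $x_1=o$ and $K_n=\{x_1,\dots,x_n\}$, where $x_{n+1}$ is the outer endpoint of the edge $e_n\in\partial K_n$ of smallest label. The edges $e_n$ form the \emph{invasion tree} of $o$. Let $\F_n$ be generated by $x_1,\dots,x_n$ and the labels of all edges that meet $K_n$.
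\end{definition}

Note that $e_n$ and $x_{n+1}$ are $\F_n$-measurable. Given $\F_n$, the labels of the edges that do not meet $K_n$ are independent and uniform. The same holds at stopping times and for $n=\infty$. We recall three facts.
\begin{itemize}
\item[(I1)] Invasion trees are contained in $F$. Two vertices are in the same tree of $F$ if and only if the vertex sets of their invasions have finite symmetric difference (Propositions 3.3 and 3.4 in \cite{LPS}, valid on every locally finite graph).
\item[(I2)] $K_n\cap I_q\neq\emptyset$ if and only if $e_k$ is $q$-open for all $k\geq n$. This is immediate from the definition.
\item[(I3)] On a quasitransitive graph, the invasion meets $I_p$ for every $p>p_c$ a.s.\ \cite{HPS}.
\end{itemize}

We use the Mass Transport Principle (MTP) in the following form; see Chapter 8 of \cite{LP}. For a $\Gamma$-invariant random transport, the maximum over vertices of the expected mass sent and the maximum of the expected mass received are within a constant factor of each other.

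\section{Types and rays}

The first lemma is due to Lyons, Peres and Schramm \cite{LPS}. We include a proof because we also need it on the graph of Theorem \ref{counter}. The proof uses only (I1)--(I3), the finiteness of critical clusters and the MTP.

\begin{lemma}\label{oneend}
Every tree of $F$ has one end a.s.
\end{lemma}

\begin{proof}
The invasion uses infinitely many labels above $p_c$, and finitely many above any $p>p_c$. So infinitely many $e_k$ have a larger label than all later invaded edges. Everything invaded after such an edge is reached through it. Hence the invasion tree of a vertex contains a unique infinite simple path from that vertex, and by (I1) these paths coalesce within each tree of $F$.

For $p>p_c$, let each vertex send mass 1 to the first endpoint of the last edge of label above $p$ on its path, if there is one. All vertices behind such an edge send their mass to it, so by the MTP there are finitely many of them. As $p\downarrow p_c$, these edges go to infinity along each of the paths. Thus no tree has a second end.
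\end{proof}

Let $\ray(x)$ be the infinite simple path in $F$ that starts at $x$. It lies in the invasion tree of $x$, so it is $p$-open if and only if $x\in I_p$.

\begin{lemma}\label{stable}
Let $\gamma$ be a path in $F(\lambda')$, and let $\lambda$ agree with $\lambda'$ on $\gamma$. Then $\gamma\subset F(\lambda)$ in both of the following cases.
\begin{itemize}
\item[(a)] $\lambda\geq\lambda'$.
\item[(b)] The path $\gamma$ is $p$-open and disjoint from a finite set $H\subset V$, we have $\lambda=\lambda'$ on the edges that do not meet $H$, and at most one edge of $\partial H$ is $p$-open for $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $e\in\gamma$ has the largest $\lambda$-label on a cycle or biinfinite path $P$. In case (a) it also has the largest $\lambda'$-label there. In case (b), $P$ is $p$-open for $\lambda$. It cannot visit $H$, as it would have to cross $\partial H$ twice, so $\lambda=\lambda'$ on $P$. Both cases contradict $e\in F(\lambda')$.
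\end{proof}

Fix a type $f$. The next lemma says that it is a tail property. Reductions of this kind appear in \cite{HN} and, for general oriented forests, in \cite{BK}. The use of local approximations goes back to Lyons and Schramm \cite{LS}.

\begin{lemma}\label{tail}
Let $\lambda'$ be obtained from $\lambda$ by resampling the labels of a fixed finite set of edges. Almost surely, $f(\lambda,z)=f(\lambda',z)$ for every $z$ that has the same ray in $F(\lambda)$ and $F(\lambda')$.
\end{lemma}

\begin{proof}
Let $A$ be the event that a fixed $z$ has the same ray in both forests. Changing one label changes at most two edges of the forest (Proposition 2.1 in \cite{T}). So on $A$, by Lemma \ref{oneend}, the component $T_0$ of $z$ in $F(\lambda)\cap F(\lambda')$ contains all but finitely many vertices of both trees of $z$.

Take new independent uniform variables $u(e)$. Let $Q_\delta$ and $Q'_\delta$ be the components of $z$ in $F(\lambda)$ and $F(\lambda')$ after removing the edges with $u(e)<\delta$. They are finite, and they increase to the two trees of $z$ as $\delta\downarrow0$. They have the same intersection with $T_0$, so on $A$ their symmetric difference stays bounded.

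Let $f_j(\lambda,x)$ be the conditional expectation of $f(\lambda,x)$ given the labels within distance $j$ of $x$. Then $\alpha_j:=\max_x\E|f-f_j|(\lambda,x)\to0$. Since $f$ is constant on $Q_\delta$, the MTP gives
$$\E\Big|f(\lambda,z)-\frac1{|Q_\delta|}\sum_{x\in Q_\delta}f_j(\lambda,x)\Big|\lesssim\alpha_j ,$$
and likewise for $\lambda'$ and $Q'_\delta$. We have $f_j(\lambda,x)=f_j(\lambda',x)$ for all but finitely many $x$. So on $A$ the difference of the two averages tends to 0 as $\delta\downarrow0$. Hence $\P(A,\ f(\lambda,z)\neq f(\lambda',z))\lesssim\alpha_j$ for every $j$.
\end{proof}

Lemma \ref{tail} holds simultaneously for all finite sets of edges, so we may apply it to random ones.

\begin{corollary}\label{meas}
The colour of $o$ is $\F_\infty$-measurable, up to a null set.
\end{corollary}

\begin{proof}
Given $\F_\infty$, the unrevealed labels are independent. Resampling finitely many of them changes neither the invasion nor $\ray(o)$, hence not the colour of $o$. Apply Kolmogorov's 0--1 law.
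\end{proof}

\begin{lemma}\label{dom}
Condition on $\ray(y)$, the labels along it, and the colour of $y$. Then the set of $p$-open edges not on $\ray(y)$ is stochastically dominated by Bernoulli($p$) percolation.
\end{lemma}

\begin{proof}
Fix an edge $e$ and all other labels. If $e\notin\ray(y)$, then increasing $\lambda(e)$ changes neither the ray nor the colour, by Lemmas \ref{stable}(a) and \ref{tail}. So, up to null sets, the values of $\lambda(e)$ with $e\notin\ray(y)$ form an interval $(s,1]$, on which the data in our conditioning are constant. Given these data and all other labels, an edge $e\notin\ray(y)$ is therefore $p$-open with probability $(p-s)_+/(1-s)\leq p$. Revealing the edges one by one gives the domination.
\end{proof}

\section{Capacity and red rays}

For a finitely supported $g:V\to\mathbb R$ let $\En(g)=\sum_{v,w}g(v)g(w)\tau(v,w)$. This form is positive semidefinite, being the expectation of $\sum_C(\sum_{v\in C}g(v))^2$ over the critical clusters $C$. For a finite nonempty $K\subset V$ define
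$$\Cp(K)^{-1}=\min\{\En(\mu):\ \mu\text{ is a probability measure on }K\}.$$
The capacity $\Cp(K)$ is increasing in $K$.

Let $R_p$ be the set of red vertices of $I_p$. Say that red is \emph{dominant at $p$} if $\max_x\P(x\in R_p)\geq\theta(p)/2$. At each $p$, at least one of the two colours is dominant. The expected number of red $p$-open rays that start next to $K$ and avoid it is measured by
$$\nu_p(K)=\sum_{(x,y)\in\partial K}\P\big(y\in R_p,\ \ray(y)\cap K=\emptyset\big).$$

\begin{proposition}\label{exits}
There is an $\eps_0>0$ such that if $0<\eps\leq\eps_0$ and red is dominant at $p=p_c+\eps$, then every finite nonempty $K$ satisfies
$$\nu_p(K)\gtrsim\min\{\eps\Cp(K),\ \eps^{-1}\}.$$
\end{proposition}

Being red is not a monotone event, so correlation inequalities do not apply to it. In the proof the colour is handled by mass transport and by Lemma \ref{dom}, and all other estimates ignore it.

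\begin{proof}
Write $\theta=\theta(p)$. Following \cite{AB}, declare each vertex a \emph{ghost} with probability $h=B\eps^2$, independently of everything else. The large constant $B$ is chosen below, and $\eps_0$ is then taken small enough. Let $M(s)$ be the maximum over $x$ of the probability that the $s$-open cluster of $x$ contains a ghost. By \eqref{mf2}, $M(p_c)\lesssim\sqrt h$.

Given $C_x$, each edge of $\partial C_x$ is $p$-open with probability $\eps/(1-p_c)$, and the labels of the edges not meeting $C_x$ are independent and uniform. A union bound over $\partial C_x$ and \eqref{mf2} give
$$M(p)-M(p_c)\lesssim\eps M(p)\max_x\E\big[|C_x|(1-h)^{|C_x|}\big]\lesssim B^{-1/2}M(p).$$
A set of $s-1$ vertices contains at most one ghost with probability $\lesssim 1\wedge(hs)^{-1}$. So the same union bound gives
$$\P\big(w\in I_p,\ C_w\setminus\{w\}\text{ contains at most one ghost}\big)\lesssim\eps\theta\,\E\big[|C_w|\wedge h^{-1}\big]\lesssim B^{-1/2}\theta .$$
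Fix $B$ so that $M(p)\leq 2M(p_c)$ and the last probability is at most $\theta/8$. From now on $M(p)\lesssim\eps$.

The invasion from a vertex begins by exhausting its critical cluster. Hence the $p_c$-open edges of $F$ form a spanning tree $T_x$ of each $C_x$. All vertices of $C_x$ have the same colour, and either all or none are in $I_p$. Call $x$ \emph{central} if at least two components of $T_x\setminus\{x\}$ contain a ghost. We first show that
\begin{equation}\label{first}
\max_x\P(x\text{ is central},\ x\in R_p)\gtrsim\eps^2 .
\end{equation}
A \emph{fork} of $w$ is a vertex that is the median in $T_w$ of $w$ and two distinct ghosts other than $w$. By the BK inequality and \eqref{mf2}, $w$ has a fork within $T_w$-distance $\ell$ with probability $\lesssim\ell M(p_c)^2\lesssim\ell\eps^2$. As $\theta\gtrsim\eps$, we can choose an integer $\ell\gtrsim\eps^{-1}$ for which this probability is at most $\theta/8$. Call $w$ \emph{good} if it is a ghost, $w\in R_p$, and $w$ has a fork but none within distance $\ell$. Since red is dominant, some $w$ is good with probability at least $h\theta/4$.

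Let each good $w$ send mass 1 to each of the $\ell$ vertices that follow it on the path to its nearest fork. Such a vertex $x$ is central and belongs to $R_p$. One component of $T_x\setminus\{x\}$ contains $w$ and no other ghost. All other ghosts of $T_x$, of which there are at least two, lie in a single other component, since otherwise $w$ would have a nearer fork. Thus $x$ determines $w$ and receives mass at most 1. By the MTP, the left side of \eqref{first} is $\gtrsim\ell h\theta\gtrsim\eps^2$.

Let $O$ be an orbit on which the maximum in \eqref{first} is attained, and let $r$ be the largest distance from a vertex to $O$. Write $K^j$ for the $j$-neighbourhood of $K$. Take a probability measure of minimal energy on $K$ and move each atom to a nearest vertex of $O$. The result is a probability measure $\mu$ on $K^r\cap O$, and $\En(\mu)\leq p_c^{-2r}/\Cp(K)$ by Harris' inequality. Put
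$$X=\sum_x\mu(x)\1\{x\text{ is central},\ x\in R_p\},$$
so that $\E X\gtrsim\eps^2$.

Suppose that $x$ and $x'$ are both central. If $C_x\neq C_{x'}$, there are four edge-disjoint $p_c$-open paths to distinct ghosts, two from $x$ and two from $x'$. If $C_x=C_{x'}$, there are paths in $T_x$ from $x$ and from $x'$ to distinct ghosts that are edge-disjoint from each other and from the path joining $x$ to $x'$. The BK inequality gives $\E X^2\lesssim\eps^4+\eps^2\En(\mu)$. Therefore
\begin{equation}\label{hit}
\P(X>0)\geq\frac{(\E X)^2}{\E X^2}\gtrsim\min\{1,\eps^2\Cp(K)\}.
\end{equation}

Suppose that $x\in K^r\cap R_p$ is central, and let $(u,y)$ be the last edge of $\ray(x)$ in $\partial K^r$. Then $y\in R_p$ and $\ray(y)$ avoids $K^r$. Some component of $T_x\setminus\{x\}$ contains a ghost and is disjoint from $\ray(x)$. So $u$ is joined to a ghost by a $p$-open path that uses no edge of $\ray(y)$. Summing over $(u,y)$ and applying Lemma \ref{dom}, we get
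$$\P(X>0)\leq M(p)\,\nu_p(K^r)\lesssim\eps\,\nu_p(K^r).$$
With \eqref{hit}, this is the required bound with $\nu_p(K^r)$ in place of $\nu_p(K)$.

It remains to show that $\nu_p(K)\gtrsim\nu_p(K^1)$ for every $K$, as this can be iterated $r$ times. Let $(x,y)\in\partial K^1$. Then $x\notin K$, and $x$ has a neighbour in $K$. Suppose that $y\in R_p$ and $\ray(y)$ avoids $K^1$, and resample the edges at $x$. With probability at least $p_c(1-p)^\Delta$, the edge $\{x,y\}$ becomes $p_c$-open and no other edge at $x$ is $p$-open. In that case the ray and the colour of $y$ are unchanged, by Lemma \ref{stable}(b) with $H=\{x\}$ and Lemma \ref{tail}, and $\{x,y\}$ is in the forest. So now $x\in R_p$ and $\ray(x)$ avoids $K$. Sum over $(x,y)$, noting that each $x$ occurs at most $\Delta$ times.
\end{proof}

The next proposition takes the place of the weak insertion tolerance of \cite{T}. It lowers the label of one edge in order to redirect the invasion into a red tree.

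\begin{proposition}\label{reroute}
Let $0<\eps\leq\eps_0$, let red be dominant at $p=p_c+\eps$, and let $p_c+2\eps\leq q<1$. For $n\geq1$, $0\leq k\leq n$, $A\in\F_k$ and $s>0$,
$$\min\{\eps s,\eps^{-1}\}\;\P\big(A,\ K_n\cap I_q=\emptyset,\ \Cp(K_n)\geq s\big)\lesssim\frac{\P(A,\ o\text{ is red})}{q-p_c}+k .$$
\end{proposition}

\begin{proof}
Let $\sigma=\inf\{j\geq n:\lambda(e_j)>q\}$. This is a stopping time, and by (I2) it is finite exactly when $K_n\cap I_q=\emptyset$. In that case no edge of $\partial K_\sigma$ is $q$-open, so $K_\sigma\cap I_q=\emptyset$.

On $\{\sigma<\infty\}$, obtain $\lambda'$ by resampling the edges that meet $K_\sigma$. Given $\F_\sigma$, the labels $\lambda'$ are independent and uniform. Suppose that, for $\lambda'$, a vertex $y$ is in $R_p$ and its ray avoids $K_\sigma$. Then $y\in R_p$ for $\lambda$ too, by Lemma \ref{stable}(b) with $H=K_\sigma$ and Lemma \ref{tail}. Hence, on $\{\sigma<\infty\}$,
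\begin{equation}\label{count}
\E\big[\,|\{(x,y)\in\partial K_\sigma:y\in R_p\}|\ \big|\ \F_\sigma\big]\geq\nu_p(K_\sigma)\gtrsim\min\{\eps\Cp(K_n),\eps^{-1}\}.
\end{equation}

For an oriented edge $e=(x,y)$, let $D_e$ be the event that $A$ occurs, $\sigma<\infty$, $e\in\partial K_\sigma$, $y\in R_p$, and $e$ does not meet $K_k$. At most $\Delta k$ edges meet $K_k$. So by \eqref{count} it suffices to prove
\begin{equation}\label{sum}
(q-p)\sum_e\P(D_e)\leq\P(A,\ o\text{ is red}).
\end{equation}
Resample $\lambda(e)$, and suppose that $D_e$ held and that the new label is in $(p,q]$. This has probability $(q-p)\P(D_e)$. The set $I_p$ does not change, and $y$ stays red by Lemmas \ref{stable}(b) and \ref{tail}. The invasion is unchanged until it reaches $x$, so $A$ still occurs. From then on, until it takes $e$, it takes only $q$-open edges and so remains inside the old set $K_\sigma$. This set is finite, so $e$ is eventually taken. Thus, for the new labels, $A$ occurs, $o$ is red, and $e$ is the edge through which the invasion first enters $I_p$. These events are disjoint for different $e$, which proves \eqref{sum}.
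\end{proof}

\section{The capacity of the invasion}

To apply Proposition \ref{reroute} we need the invasion to build up a capacity of order $\eps^{-2}$ before it reaches $I_{p_c+2\eps}$. We show that reaching this set takes at least of order $\eps^{-2}$ steps, and that the capacity grows linearly with the number of steps.

\begin{lemma}\label{late}
$\P(K_n\cap I_q\neq\emptyset)\leq\Delta\,\theta(q)\sqrt n$ for all $n\geq 1$ and $q$.
\end{lemma}

\begin{proof}
Let $X_k=\P(K_k\cap I_q\neq\emptyset\mid\F_k)$ and $\beta=\Delta\theta(q)$. The set $K_k$ meets $I_q$ exactly when some $q$-open edge of $\partial K_k$ leads to an infinite $q$-open path that avoids $K_k$. In particular, $X_1\leq\beta$. Let $Y_k$ be the conditional probability, given $\F_k$, that some $q$-open edge of $\partial K_k$ leads to an infinite $q$-open path that avoids $K_{k+1}$. At most $\Delta$ edges of $\partial K_{k+1}$ are not in $\partial K_k$, so $Y_k\leq X_{k+1}\leq Y_k+\beta$.

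If $e_k$ is not $q$-open, then $Y_k=0$ and $X_{k+1}\leq\beta$. If it is, then $K_k$ meets $I_q$ if and only if $K_{k+1}$ does. So $X_{k+1}$ has conditional mean $X_k$ and conditional variance at most $\beta^2$. In both cases $\E[X_{k+1}^2\mid\F_k]\leq X_k^2+\beta^2$. Hence $\E X_n^2\leq n\beta^2$.
\end{proof}

Let $Z_n$ be the number of critical clusters that intersect $K_n$.

\begin{lemma}\label{few}
For $n\geq 1$ and $a\geq1$,
$$\P\big(Z_n\leq a\sqrt n,\ \Cp(K_n)<na^{-3/2}\big)\lesssim a^{-1/2}.$$
\end{lemma}

\begin{proof}
The invasion exhausts critical clusters one after another. Let $x_{t_i}$ be the first vertex of the $i$th one, let $S_i$ be the intersection of that cluster with $K_n$, and let $\G_i=\F_{t_i-1}$. Then $x_{t_i}$ is $\G_i$-measurable and $S_i$ is $\G_{i+1}$-measurable. The clusters from the $i$th on are spanned by edges whose labels are unrevealed in $\G_i$.

Put $m=na^{-3}$. Call $S_i$ \emph{large} if $|S_i|\geq m$, and let $S$ be the union of the large $S_i$. By \eqref{mf2}, $\E[|S_i|\wedge m\mid\G_i]\lesssim\sqrt m$. So the sets $S_i$ with $i\leq a\sqrt n$ that are not large have expected total size $\lesssim a\sqrt{nm}=na^{-1/2}$, and
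$$\P(Z_n\leq a\sqrt n,\ |S|<n/2)\lesssim a^{-1/2}.$$
If $|S|\geq n/2$ and $\Cp(K_n)<na^{-3/2}$, then $\En(\1_S)\geq|S|^2/\Cp(K_n)\geq na^{3/2}/4$. By Markov's inequality it is therefore enough to show that
\begin{equation}\label{energy}
\E\,\En(\1_S)\lesssim n(n/m)^{1/3}=na .
\end{equation}

Let $g_i=\E[\1_{S_i}\1\{S_i\text{ is large}\}\mid\G_i]$ and $g=\sum_{i\leq n}g_i$. All these functions are supported in the ball of radius $n$ around $o$. Martingale differences are orthogonal for $\En$, so
$$\E\,\En(\1_S-g)\leq\E\sum_i\En(\1_{S_i}).$$
We bound the right side by the tree-graph argument of \cite{AN}. Let $v,w\in S_i$, and let $x_k$ be their last common ancestor in the invasion tree. Then $k\leq n$, and $x_k$ is joined to $v$ and $w$ by edge-disjoint $p_c$-open paths that avoid $K_{k-1}$. Given $\F_{k-1}$, such paths exist with probability at most $\tau(x_k,v)\tau(x_k,w)$. Multiplying by $\tau(v,w)$ and summing over $v,w,k$, we obtain
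\begin{equation}\label{mart}
\E\,\En(\1_S-g)\leq\nabla n .
\end{equation}

Next we bound $\En(g)$. Let $\pi=\max_x\P(|C_x|\geq m)\lesssim m^{-1/2}$. For every $v$ and $i$,
$$\E\Big[\sum_{j\geq i}g_j(v)\ \Big|\ \G_i\Big]=\P(v\text{ is in a large }S_j\text{ with }j\geq i\mid\G_i)\leq\pi .$$
Since $g(v)^2\leq2\sum_ig_i(v)\sum_{j\geq i}g_j(v)$, this gives $\E g(v)^2\leq2\pi\E g(v)$. Summing over $v$, we get $\E\|g\|_2^2\leq2\pi n$. The same computation for the numbers $\|g_i\|_1$, whose tail sums have conditional expectation at most $n$, gives $\E\|g\|_1^2\leq2n^2$.

Let $T$ be the matrix $\tau$ restricted to the ball of radius $n$. The matrix $T^3$ is positive semidefinite with diagonal entries at most $\nabla$, so all its entries are at most $\nabla$. H\"older's inequality for the spectral measure of $T$ yields
$$\En(g)=\langle g,Tg\rangle\leq\langle g,g\rangle^{2/3}\langle g,T^3g\rangle^{1/3}\leq\nabla^{1/3}\|g\|_2^{4/3}\|g\|_1^{2/3}.$$
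By H\"older's inequality again, $\E\,\En(g)\lesssim(\pi n)^{2/3}n^{2/3}\lesssim n(n/m)^{1/3}$. Together with \eqref{mart}, this proves \eqref{energy}.
\end{proof}

It remains to show that $Z_n$ is at most of order $\sqrt n$. If it were much larger, the invasion would be using labels much more than $n^{-1/2}$ above $p_c$. But by Lemma \ref{few} its capacity would already be large enough for Proposition \ref{reroute} to rule out such labels.

\begin{proposition}\label{thin}
If $n$ is a power of $16$ and $a\geq1$, then
$$\P(Z_n>a\sqrt n)\lesssim a^{-1/8}\qquad\text{and}\qquad\P\big(\Cp(K_n)<na^{-3/2}\big)\lesssim a^{-1/8}.$$
\end{proposition}

\begin{proof}
The second bound follows from the first and Lemma \ref{few}. For the first, put $N=16n$ and
$$D=\{a\sqrt N<Z_N\leq2a\sqrt N,\ Z_N>2Z_n\}.$$
We claim that $\P(D)\lesssim a^{-1/8}$. We may assume that $a$ exceeds a large constant. Set
$$s=n(4a)^{-3/2},\qquad\eps=s^{-1/2},\qquad t=a^{7/8}n^{-1/2},\qquad q=p_c+t,$$
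so that $\eps/t\lesssim a^{-1/8}$. We split $D$ into three parts.

First, on $D$ we have $Z_n\leq4a\sqrt n$. So $\P(D,\ \Cp(K_n)<s)\lesssim a^{-1/2}$ by Lemma \ref{few}.

Second,
$$\P\big(K_n\cap I_q=\emptyset,\ \Cp(K_n)\geq s\big)\lesssim\eps/t\lesssim a^{-1/8}.$$
If $q\geq1$, the event is empty. Otherwise $2\eps\leq t$ and $\eps\leq\eps_0$, because $a$ is large, and the bound is Proposition \ref{reroute} with $k=0$ for the type that colours every vertex red.

Third, if $K_n\cap I_q\neq\emptyset$, then by (I2) the difference $Z_N-Z_n$ is at most the number of edges that meet $K_N$ and have label in $(p_c,q]$. There are at most $\Delta N$ edges meeting $K_N$, and each has a uniform label at the moment it is revealed. So this number has mean at most $\Delta Nt$. On $D$ we have $Z_N-Z_n>a\sqrt N/2$, and therefore
$$\P(D,\ K_n\cap I_q\neq\emptyset)\lesssim t\sqrt N/a\lesssim a^{-1/8}.$$
This proves the claim.

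Summing the claim over $a,2a,4a,\dots$ gives $\P(Z_N>a\sqrt N,\ Z_N>2Z_n)\leq Ca^{-1/8}$ for a constant $C$. If instead $a\sqrt N<Z_N\leq2Z_n$, then $Z_n>2a\sqrt n$. So the numbers $u_j(a)=\P(Z_{16^j}>4^ja)$ satisfy
$$u_{j+1}(a)\leq Ca^{-1/8}+u_j(2a),\qquad u_0(a)=0\qquad(a\geq1).$$
Iterating, $u_j(a)\leq C\sum_{i\geq0}(2^ia)^{-1/8}\lesssim a^{-1/8}$.
\end{proof}

\section{Indistinguishability of the trees}\label{s.ind}

As in \cite{LS} and \cite{T}, we reach a contradiction by changing the colour of $o$ without touching a local event that predicts it. There, a single pivotal edge can be inserted at bounded cost, and a random walk is used to find one far from $o$. Here the new label has to fall in a window of width $\eps$, so each modification has probability only of order $\eps$. The previous two sections supply of order $1/\eps$ edges that can be modified, and the resulting events are disjoint.

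\begin{proof}[Proof of Theorem \ref{main}]
As explained in the introduction, it suffices to prove Part 1. Fix a type, and suppose that
$$b=\min\{\P(o\text{ is red}),\P(o\text{ is blue})\}>0 .$$
Let $n$ run through the large powers of 16, and put $\eps_n=\eta n^{-1/2}$ and $q_n=p_c+2\eps_n$. By Lemma \ref{late}, \eqref{mf} and Proposition \ref{thin}, we can fix $\eta,\delta\in(0,1)$ such that
$$\P(K_n\cap I_{q_n}\neq\emptyset)\leq b/4\qquad\text{and}\qquad\P(\Cp(K_n)<\delta n)\leq b/4 .$$
After exchanging the colours if necessary, red is dominant at $p_c+\eps_n$ for infinitely many of these $n$.

Let $0<\alpha<b/4$. By Corollary \ref{meas} there are $k$ and $A\in\F_k$ with $\P(A\,\triangle\,\{o\text{ is blue}\})<\alpha$. Then $\P(A,\ o\text{ is red})<\alpha$, while
$$\P\big(A,\ K_n\cap I_{q_n}=\emptyset,\ \Cp(K_n)\geq\delta n\big)\geq b/4 .$$
Apply Proposition \ref{reroute} with $s=\delta n$ and multiply by $\eps_n$. For infinitely many $n$ we obtain
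$$\delta\eta^2b\lesssim\alpha+k\eps_n .$$
Letting first $n\to\infty$ and then $\alpha\to0$ gives a contradiction.

So the colour of $o$ is a.s.\ constant, and $o$ was arbitrary. Two neighbours are in the same tree with positive probability, since the edge between them may have the smallest label at one of them. Hence the constant is the same for all vertices.
\end{proof}

\begin{remark}
By (I1), Theorem \ref{main} contains a 0--1 law for invasion percolation. Under the triangle condition, the set of invaded vertices has probability 0 or 1 of satisfying any given measurable $\Gamma$-invariant property that is unaffected by finite changes.
\end{remark}

We finish with the example. It has two halves, and in each of them percolation becomes easier as one moves towards infinity. An invasion that has gone far enough in one half uses labels too small to cross to the other.

\begin{proof}[Proof of Theorem \ref{counter}]
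For $n\geq1$ let $X_n$ be a connected graph on $2^n$ vertices with degrees at most 64. For large $n$ we require that every set $S$ of at most half the vertices has at least $16|S|$ boundary edges. Random 64-regular graphs have this property with high probability \cite{Bo}.

Take the ternary canopy tree. Its leaves have height 1, every node has one parent, and every node of height $n\geq2$ has three children of height $n-1$. Replace each node of height $n$ by a copy of $X_n$, called a \emph{hub}. Replace each edge between heights $n$ and $n+1$ by $2^{n+1}$ internally disjoint paths, called \emph{strands}, of length $L_n=n+\lceil\sqrt n\,\rceil$. Attach them, in a pattern depending only on $n$, so that one ends at each vertex of the upper hub and two end at each vertex of the lower hub. Take a red and a blue copy of this graph, and join corresponding hubs of height 1 by an edge. All degrees so far are at most 69. Finally, attach 70 pendant leaves to every blue vertex. Call the result $G$.

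Since $\sum_n3^{-n}2^nL_n<\infty$, the finite graphs built in the same way from finite ternary trees converge locally to $G$ with a random root. This limit is unimodular, and it is ergodic because the unrooted graph is deterministic.

Fix a leaf of the canopy tree. For either colour, let $H_n$ be the hub of its ancestor of height $n$, and let $J_n$ be the largest $\frac12$-open cluster of the graph $H_n$. The strands from $H_n$ to $H_{n+1}$ in the two colours cut a finite set off from infinity, and these sets exhaust $G$. The probability that one of these strands is $\frac12$-open is at most $2^{n+2-L_n}\to0$. So all $\frac12$-open clusters are finite.

Put $q_n=2^{-1+2/\sqrt n}$, which decreases to $\frac12$. Almost surely the following hold in both colours for all large $n$.
\begin{itemize}
\item[(i)] $|J_n|\geq\frac78|H_n|$, and every component of the graph $H_n\setminus J_n$ has fewer than $n$ vertices.
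\item[(ii)] Some $q_n$-open strand joins $J_n$ to $J_{n+1}$.
\item[(iii)] No component of $H_n\setminus J_n$ is met by two $0.6$-open strands.
\item[(iv)] No $q_{n-1}$-open path descends from $H_n$ to a hub of height 1.
\end{itemize}
Each of these follows from the Borel--Cantelli lemma, as we now check.

For (i), a set $S\subset H_n$ with $|S|\leq|H_n|/2$ has no $\frac12$-open boundary edge in $H_n$ with probability at most $2^{-16|S|}$. A union bound excludes all such sets with $|S|\geq|H_n|/8$, which forces $|J_n|\geq\frac78|H_n|$. There are at most $(64e)^s$ connected sets of size $s$ through a given vertex, so another union bound excludes the connected ones with $|S|\geq n$. The same count shows that any given vertex of $H_n$ lies in $J_n$ with probability at least $1/2$.

For (ii), given (i), at least $2^n$ strands join $J_n$ to $J_{n+1}$. Each is $q_n$-open with probability at least $2^{-n+\sqrt n-1}$, independently of the others.

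For (iii), given (i), there are at most $25n2^n$ relevant pairs of strands. Each pair is $0.6$-open with probability at most $0.36^n$.

For (iv), there are $3^{n-1}$ hubs to descend to, and the way to each must traverse a strand above every height $j<n$. For $j\leq(n-1)/16$ this is possible with probability at most $2^{j+1}q_{n-1}^{L_j}\leq2^{2-\sqrt j/2}$, independently for different $j$. The total probability is at most $3^n2^{-cn^{3/2}}$ for some $c>0$ and large $n$.

By (ii), $J_n\subset I_{q_n}$ for large $n$, so $p_c=\frac12$. Start an invasion at $x\in J_m$, where $m$ is so large that $q_m\leq0.6$ and (i)--(iv) hold from $m$ on. It uses only $q_m$-open edges. We claim that it never reaches a hub of height 1. Otherwise, consider the path in the invasion tree from $x$ to the first vertex reached in such a hub. Let $H_n$, $n\geq m$, be the highest of the hubs $H_j$ on this path. If $n=m$, this contradicts (iv). If $n>m$, the path visits $J_{n-1}$ before $H_n$: either it starts there, or it enters and leaves $H_{n-1}$ along two $0.6$-open strands and (iii) applies. By (I2), its descent from $H_n$ is then $q_{n-1}$-open, again contradicting (iv).

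Thus this invasion stays in its own colour, apart from pendant leaves. It passes through every $H_n$ with $n>m$, and by (iii) it meets every such $J_n$. Each $J_n$ lies in a single tree of $F$. By (I1), the red sets $J_n$ with $n$ large lie in one tree, and the blue ones lie in a different tree.

Now consider the invasion from an arbitrary vertex. For large $n$, the first vertex it reaches in one of the two hubs $H_n$ is determined by the labels below these hubs. Given those labels, that vertex lies in $J_n$ with probability at least $1/2$. By the conditional Borel--Cantelli lemma this happens for infinitely many $n$. Hence there are exactly two trees, and (I3) holds on $G$. By the proof of Lemma \ref{oneend}, both trees have one end.

Pendant edges always belong to $F$. So along any ray of one tree the degrees are eventually at most 69, and along any ray of the other they are eventually at least 70. The two trees are therefore not isomorphic. Finally, the FMSF contains the WMSF and has no cycles, so it has at most one further edge. The MTP excludes a single distinguished edge, so the two forests coincide.
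\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AB} M. Aizenman and D. Barsky, Sharpness of the phase transition in percolation models, \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{AN} M. Aizenman and C. Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).

\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random networks, \emph{Electron. J. Probab.} 12 (2007).

\bibitem{BK} F. Baccelli and A. Khezeli, Indistinguishability in one-or-two-ended forests on unimodular random graphs, arXiv:2603.19717.

\bibitem{BGP} T. Bai, C. Gu and Y. Peres, The minimal spanning forest is disconnected in high dimensions, arXiv:2612.09960.

\bibitem{BA} D. Barsky and M. Aizenman, Percolation critical exponents under the triangle condition, \emph{Ann. Probab.} 19 (1991).

\bibitem{Bo} B. Bollob\'as, The isoperimetric number of random regular graphs, \emph{European J. Combin.} 9 (1988).

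\bibitem{CI} I. Chifan and A. Ioana, Ergodic subequivalence relations induced by a Bernoulli action, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{FH} R. Fitzner and R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, \emph{Electron. J. Probab.} 22 (2017).

\bibitem{HPS} O. H\"aggstr\"om, Y. Peres and R. Schonmann, Percolation on transitive graphs as a coalescent process: relentless merging followed by simultaneous uniqueness, in \emph{Perplexing Problems in Probability}, Birkh\"auser (1999).

\bibitem{HS} T. Hara and G. Slade, Mean-field critical behaviour for percolation in high dimensions, \emph{Comm. Math. Phys.} 128 (1990).

\bibitem{H1} T. Hutchcroft, Percolation on hyperbolic graphs, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{H2} T. Hutchcroft, Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs, \emph{J. Amer. Math. Soc.} 33 (2020).

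\bibitem{H3} T. Hutchcroft, The $L^2$ boundedness condition in nonamenable percolation, \emph{Electron. J. Probab.} 25 (2020).

\bibitem{HN} T. Hutchcroft and A. Nachmias, Indistinguishability of trees in uniform spanning forests, \emph{Probab. Theory Related Fields} 168 (2017).

\bibitem{KN} G. Kozma and A. Nachmias, The Alexander--Orbach conjecture holds in high dimensions, \emph{Invent. Math.} 178 (2009).

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press (2016).

\bibitem{LPS} R. Lyons, Y. Peres and O. Schramm, Minimal spanning forests, \emph{Ann. Probab.} 34 (2006).

\bibitem{LS} R. Lyons and O. Schramm, Indistinguishability of percolation clusters, \emph{Ann. Probab.} 27 (1999).

\bibitem{O} OpenAI, Nonuniqueness of percolation on nonamenable quasi-transitive graphs, preprint (September 2026), github.com/openai/math.

\bibitem{T} \'A. Tim\'ar, Indistinguishability of the components of random spanning forests, \emph{Ann. Probab.} 46 (2018); arXiv:1506.01370.

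\end{thebibliography}
\end{document}
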